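# Dobrushin states for the Random Field Ising Model in four and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest neighbour Ising model on $\mathbb Z^D$, $D\ge4$, with independent symmetric random fields and independent random couplings. We prove that, at low temperature and weak disorder, the interface created by Dobrushin boundary conditions is rigid. For almost every disorder there are therefore infinitely many Gibbs measures, one for each height of the interface. The result covers Gaussian and Bernoulli fields and the bond diluted model, and it has a zero temperature version.

## 1 Introduction

We consider the Ising model on $\mathbb Z^D$ in a symmetric i.i.d. random field, and we allow the couplings to be random too. The boundary spins are $+$ above a horizontal hyperplane and $-$ below it. We ask whether the resulting interface stays near the hyperplane as the volume grows. If it does, the limiting Gibbs measure is called a Dobrushin state.

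Without disorder such states exist at low temperature for $D\ge3$ [D, vB]. In a weak random field the two pure phases survive for $D\ge3$ [BK, DZ], but not for $D\le2$ [AW]. For the interface, the heuristic of Imry and Ma [IM] applies in dimension $d=D-1$. Raising a piece of diameter $L$ by one unit costs $L^{d-1}$, while the disorder contributes $L^{d/2}$. One thus expects rigidity exactly when $D\ge4$.

Bovier and Külske [BoK1, BoK2] confirmed this threshold for solid-on-solid models, where the interface is a graph and the two phases are frozen. Other effective models are studied in [DHP, DEHP]. For the Ising model itself, the closest result is that of Bassan, Gilboa and Peled [BGP]. They prove rigidity for $D\ge4$ at zero temperature, with no field and with sufficiently concentrated couplings. There too the phases are constant configurations. As far as we know, the problem was open in a random field at every temperature, zero included, and for random couplings at positive temperature.

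In this paper we settle both cases, for weak disorder and low temperature, in every dimension $D\ge4$. The difficulty is that both phases now contain droplets at all heights. Lowering part of the interface by translating a vertical column cuts infinitely many of them, so transformations of the disorder like those of [DZ, BGP] do not apply directly.

We follow the scheme of Cassandro, Orlandi and Picco [COP1, COP2] for the one dimensional long range model. Defects are grouped into contours whose mutual distances are controlled by the smaller of the two masses [FS, CFMP]; see [ABEH] for a version in higher dimension. Contours are erased starting from the smallest. At each mass, the cost of a contour is compared with the fluctuation of the free energy gained by erasing it. In our setting this grouping also allows a piece of interface to be erased inside finitely many boxes, with no translation.

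The free energy of the smaller contours acts on the larger ones as a new centered field, as in [BK, BoK1]. We control it by induction on the mass, in the spirit of [Z], and without a cluster expansion. We also borrow the coarse graining of [FFS], the exchange of two samples of [vdB], the percolation recursion of [G], and the resampling argument of [MT]. The forms we need are all proved below.

## 2 Model, notations and main results

### 2.1 The model

Let $D=d+1$ with $d\ge3$. A site is written $x=(y,j)$, where $j\in\mathbb Z$ is its height. The sites of a given height form a layer. An edge is horizontal if it lies in a layer, and vertical otherwise. Distances are in the sup norm, and an edge is located at its midpoint. $B(x,L)$ is the set of sites within distance $L$ of $x$. Constants $C,c>0$ depend only on $D$.

The disorder $\omega$ consists of i.i.d. symmetric fields $h_x$ and, independently, i.i.d. couplings $J_e$. We assume
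$$\mathbb E\,e^{|h_x|}\le1+\epsilon,\qquad \mathbb E\,e^{|J_e-1|}\le1+\epsilon .\tag{2.1}$$
The disorder in a set means the variables attached to its sites and edges. For $\sigma\in\{-1,+1\}^{\mathbb Z^D}$ the formal Hamiltonian is
$$H(\sigma)=\sum_{e=\{x,x'\}}J_e\,\mathbf 1\{\sigma_x\ne\sigma_{x'}\}-\sum_xh_x\sigma_x .$$
We only use differences of $H$ between configurations that differ at finitely many sites.

For $k\in\mathbb Z\cup\{\pm\infty\}$, the *flat* configuration $\zeta^k$ equals $+1$ at heights $j\ge k$ and $-1$ elsewhere. Let $\mu^k_N$ be the Gibbs measure at inverse temperature $\beta$ in the cylinder $\Lambda_N=[-N,N]^d\times\mathbb Z$, with boundary condition $\zeta^k$.

This measure is almost surely unique. Indeed, in both directions there are infinitely many layers on which the disorder acting on $\Lambda_N$ is bounded by a fixed constant. Two independent samples agree on infinitely many of these, in both directions, and the Markov property gives uniqueness. So $\mu_N^k$ is the limit of the usual finite box measures as the height of the box grows.

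### 2.2 Main result

For an integer $L\ge0$, let $\mathcal D^k(x,L)$ be the event that some path, on all of whose sites $\sigma\ne\zeta^k$, joins $x$ to a site at distance $L$. In particular $\mathcal D^k(x,0)=\{\sigma_x\ne\zeta^k_x\}$.

**Theorem 2.1.** *Let $D\ge4$ and $0<\delta<1/2$. There are $\epsilon_0>0$ and $\beta_0$ such that the following holds if (2.1) is satisfied with $\epsilon\le\epsilon_0$ and $\beta_0\le\beta<\infty$.*

*(i) For all $k,N,x,L$,*
$$\mathbb E\,\mu^k_N\big[\mathcal D^k(x,L)\big]\le\delta\,(1+L)^{-2}.\tag{2.2}$$

*(ii) Almost surely $\mu^k_N$ converges, as $N\to\infty$, to a Gibbs measure $\mu^k$. This measure satisfies (2.2) and is covariant under horizontal translations of the disorder.*

*(iii) Almost surely the measures $\mu^k$ are pairwise distinct. For finite $k$, $\mu^k$ is not a mixture of $\mu^{+\infty}$ and $\mu^{-\infty}$.*

A ground configuration is one whose energy cannot be lowered by changing finitely many spins.

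**Corollary 2.2.** *Under the same assumption on the disorder, for each $k$ there is a horizontally covariant random probability measure that is carried by ground configurations and satisfies (2.2).*

**Remark.** Condition (2.1) holds for $J\equiv1$ with a Gaussian or Bernoulli field of small variance. It also holds when a small fraction of the bonds is removed or made antiferromagnetic. We prove nothing for $D=3$, where the theorem is expected to fail.

### 2.3 Contours

A *defect* of $\sigma$ is a horizontal edge whose two spins differ, or a vertical edge with $+$ below and $-$ above. We write $\partial\sigma$ for the set of defects. A configuration with no defect in a box coincides there with a flat one.

A partition of a finite set of edges is *separated* if any two of its parts satisfy
$$\operatorname{dist}(\Gamma,\Gamma')>20\min\{|\Gamma|,|\Gamma'|\}.$$
A *contour* is a finite nonempty set of edges whose only separated partition is the trivial one. Its *mass* is $|\Gamma|$. It *passes through* the endpoints of its edges. Its *halo* is the set of sites within distance $40|\Gamma|$ of it. We put $B^*(m,x)=B(x,60m^2)$.

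The next lemma is proved in Section 7.

**Lemma 2.3.** *(a) A finite set of edges has exactly one separated partition into contours. This partition refines every separated partition.*

*(b) There are at most $e^{Cm}$ contours of mass $m$ through $x$, and their halos lie in $B^*(m,x)$. For $1\le u\le m$, there is a family of at most $\exp(C\frac mu\log2u)$ sets, each of at most $5m/u$ edges, such that each of these contours lies within distance $20u^2$ of one of the sets.*

*(c) Let $\Gamma\subset\partial\sigma$ be finite, with $\operatorname{dist}(\Gamma,\partial\sigma\setminus\Gamma)>20|\Gamma|$. Exactly one finite modification of $\sigma$ has defect set $\partial\sigma\setminus\Gamma$. It differs from $\sigma$ only within distance $5|\Gamma|$ of $\Gamma$.*

We call the operation in (c) *erasing* $\Gamma$.

Let $\tau$ be any configuration, which we call a *background*. A *decoration* of $\tau$ is a finite modification $\sigma$ such that $\partial\sigma\supset\partial\tau$ and every contour $\Gamma$ of $\partial\sigma\setminus\partial\tau$ satisfies $\operatorname{dist}(\Gamma,\partial\tau)>20|\Gamma|$. These are called the contours of the decoration. They can be erased one at a time in increasing order of mass, and this returns $\tau$. Hence
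$$\sigma_x\ne\tau_x\ \Longrightarrow\ \operatorname{dist}(x,\Gamma)\le5|\Gamma|\ \text{ for some contour }\Gamma\text{ of the decoration.}\tag{2.3}$$

If $\tau'$ is a decoration of $\tau$ with the single contour $\Gamma$, we call $(\tau,\tau')$ a *$\Gamma$-pair*. In each column, a finite modification preserves the number of upward changes from $-$ to $+$ minus the number from $+$ to $-$. So the Hamiltonian $H_0$ with $J\equiv1$, $h\equiv0$ satisfies, for every $\Gamma$-pair,
$$H_0(\tau')-H_0(\tau)\ge|\Gamma| .\tag{2.4}$$

## 3 The Imry–Ma bound

A *potential of range $\ell$* is a family of random functions $\phi_z(\tau)$, $z\in\mathbb Z^D$, with three properties:

- $\phi_z$ depends only on $\tau$ and on the disorder in $B(z,\ell)$;
- it is invariant under a simultaneous vertical translation of $z$, $\tau$ and $\omega$;
- $\mathbb E\,\phi_z(\zeta^{+\infty})=\mathbb E\,\phi_z(\zeta^{-\infty})$.

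Put $\|\phi_z\|=\sup_\tau|\phi_z(\tau)|$. For a $\Gamma$-pair, put $\Delta\phi=\sum_z[\phi_z(\tau')-\phi_z(\tau)]$. This section proves the following estimate, which is the only place where $d\ge3$ is needed.

**Proposition 3.1.** *There are $a,\ell_0,c>0$, depending only on $D$, with the following property. Let $\phi$ be a potential of range $\ell\ge\ell_0$ such that*
$$\mathbb E\exp\big(\|\phi_z\|/\ell^{D+1}\big)\le1+\ell^{-a}\quad\text{for all }z.\tag{3.1}$$
*Fix $x$ and $m\ge\ell^a$. With probability at least $1-e^{-m^c}$, we have $|\Delta\phi|\le m/\ell$ for all contours $\Gamma$ of mass $m$ through $x$ and all $\Gamma$-pairs.*

We first bound sums of small local variables along a contour.

**Lemma 3.2.** *For each integer $p\ge1$ there are $a_p,\ell_p$ such that the following holds for $\ell\ge\ell_p$ and $m\ge\ell^{a_p}$. Let $Y_z\ge0$ depend only on the disorder in $B(z,\ell)$, with $\mathbb E e^{Y_z}\le1+\ell^{-a_p}$. With probability at least $1-e^{-\sqrt m}$, every contour $\Gamma$ of mass $m$ through $x$ satisfies*
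$$\sum_{\operatorname{dist}(z,\Gamma)\le\ell}Y_z\le m\ell^{-p}.$$

*Proof.* Take $u=\ell^{p+D+1}$ and $a_p=2D(p+D+1)+p+1$. By Lemma 2.3(b), the range of summation lies in one of $\exp(C\frac mu\log2u)$ sets $W$, each with $|W|\le Cmu^{2D}$. Split $W$ into $n=(2\ell+1)^D$ classes of independent variables. Hölder's inequality gives
$$\mathbb E\exp\Big(\frac1n\sum_{z\in W}Y_z\Big)\le\exp\big(|W|\ell^{-a_p}/n\big)\le\exp\big(Cm\ell^{-p-1}/n\big).$$
By Markov's inequality and a union bound, the failure probability is at most $\exp(-m\ell^{-p}/2n)\le e^{-\sqrt m}$ for large $\ell$. ∎

*Proof of Proposition 3.1.*

**Step I. Extracting a field.** For $z=(y,i)$ put
$$f_{z,j}=\tfrac12\big[\phi_z(\zeta^j)-\phi_z(\zeta^{j+1})\big],\qquad \tilde\phi_z(\tau)=\phi_z(\tau)-\sum_jf_{z,j}\,\tau_{(y,j)} .$$
The coefficient $f_{z,j}$ vanishes unless $|i-j|\le\ell$, and $\tilde\phi_z$ takes the same value on all flat configurations.

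Define the field $f_{(y,j)}=\sum_if_{(y,i),j}$. It depends only on the disorder within distance $2\ell$. By vertical invariance its expectation telescopes to $\frac12\mathbb E[\phi_z(\zeta^{-\infty})-\phi_z(\zeta^{+\infty})]=0$.

Suppose $\operatorname{dist}(z,\Gamma)>\ell$. If $B(z,\ell)$ contains no defect of $\tau$, both $\tau$ and $\tau'$ are flat there. If it contains one, it is farther than $5m$ from $\Gamma$, so $\tau=\tau'$ there. In both cases $\tilde\phi_z(\tau')=\tilde\phi_z(\tau)$. With $v=\tau'-\tau$ we obtain
$$|\Delta\phi|\le\Big|\sum_zf_zv_z\Big|+C\ell\sum_{\operatorname{dist}(z,\Gamma)\le\ell}\|\phi_z\| .\tag{3.2}$$
The horizontal gradient of $v$ is bounded by $2$ and vanishes off $\Gamma$.

**Step II. Writing the field as a divergence.** For $t=1,2,4,\dots$ let $\rho_t$ be the uniform probability on $\{0,\dots,t-1\}^d\times\{0\}$. Changing one marginal at a time, we can write $\rho_t-\rho_{2t}=\operatorname{div}\gamma_t$. Here $\gamma_t$ is supported on horizontal edges of height $0$ in $B(0,2t)$, and $|\gamma_t|\le Ct^{1-d}$.

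Put $\xi_t=\gamma_t*f$. The variance of $\rho_t*f$ is $O(t^{-d})$, so $\rho_t*f\to0$ almost surely. Summation by parts gives
$$\Big|\sum_zf_zv_z\Big|\le2\sum_t\ \sum_{e\in\Gamma\text{ horizontal}}|\xi_t(e)| .\tag{3.3}$$

By (3.1), $\mathbb E\exp(|f_z|/3\ell^{D+2})\le2$. Since $f_z$ is centered, $\mathbb Ee^{\lambda f_z}\le\exp(C\lambda^2\ell^{2D+4})$ for $|\lambda|\le c\ell^{-D-2}$. Moreover
$$\sum_e\gamma_t(e)^2\le Ct^{2-d}\le C/t .$$
Split a layer into $(4\ell+1)^d$ independent classes and use Hölder's inequality. For $t\ge t_0:=\ell^{12D+16}$ this gives
$$\mathbb E\exp\big(\pm t^{3/8}\xi_t(e)\big)\le\exp\big(C\ell^{3D+3}t^{-1/4}\big)\le2 .$$
Let $Y^t_z$ be the sum of $(|\xi_t(e)|-t^{-1/4})_+$ over the horizontal edges $e$ containing $z$. It depends only on the disorder in $B(z,3t)$, and
$$\mathbb P[Y^t_z>0]\le Ce^{-t^{1/8}},\qquad\mathbb Ee^{Y^t_z}\le1+Ce^{-t^{1/8}}.\tag{3.4}$$

**Step III. Summing the scales.** Put $\ell'=3t_0$. The terms with $t<t_0$ in (3.3), together with the last term in (3.2), are at most
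$$(\ell')^{D+1}\sum_{\operatorname{dist}(z,\Gamma)\le\ell'}\|\phi_z\|/\ell^{D+1}.$$
Take $a=(12D+17)a_{D+2}$. Lemma 3.2, with range $\ell'$ and $p=D+2$, bounds this quantity by $m/\ell'$.

If $t\ge t_0$ and $(3t)^{a_1}\le m$, then Lemma 3.2 with $p=1$ and (3.4) give $\sum_{e\in\Gamma}|\xi_t(e)|\le m(t^{-1/4}+t^{-1})$. For all larger $t$, (3.4) and a union bound show that $Y^t$ vanishes on $B^*(m,x)$, so the same inequality holds.

The exceptional events have total probability at most $e^{-m^c}$. Outside them,
$$|\Delta\phi|\le m/\ell'+Cm\,t_0^{-1/4}\le m/\ell .\qquad∎$$

## 4 The free energy of the small contours

Fix $\Lambda$, either a cylinder $\Lambda_N$ or $\mathbb Z^D$. From now on we only allow contours all of whose edges meet $\Lambda$. No constant will depend on $\Lambda$. We assume $\beta\ge1$ and $\epsilon\le1$.

For a finite family $\mathcal A$ of contours, let $\Omega(\tau,\mathcal A)$ be the set of decorations of $\tau$ whose contours belong to $\mathcal A$. Put
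$$Z(\tau,\mathcal A)=\sum_{\sigma\in\Omega(\tau,\mathcal A)}e^{-\beta[H(\sigma)-H(\tau)]},$$
and let $\mu_{\tau,\mathcal A}$ be the corresponding probability measure. For a cube $V$, let $\mathcal A(s,V)$ be the family of contours in $V$ of mass less than $s$. A family is *regular in $V$* if it lies between $\mathcal A(s,V)$ and $\mathcal A(s+1,V)$ for some $s$.

If $(\tau,\tau')$ is a $\Gamma$-pair and $|\Gamma|=s$, the *weight* of $\Gamma$ is
$$w_V(\Gamma|\tau)=e^{-\beta[H(\tau')-H(\tau)]}\,\frac{Z(\tau',\mathcal A(s,V))}{Z(\tau,\mathcal A(s,V))}.\tag{4.1}$$
If no such $\tau'$ exists, the weight is $0$.

Put $R_s=800s^3$. We call $(s,x)$ *bad* if $w_V(\Gamma|\tau)>e^{-\beta s/4}$ for some choice of the following:

- a contour $\Gamma$ of mass $s$ through $x$, and a background $\tau$;
- a cube $V\supset B(x,R_s)$;
- a modification of the disorder outside $B(x,R_s)$.

This event depends only on the disorder in $B(x,R_s)$. Given $A$ and $\kappa$, we shall prove by induction the hypothesis
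$$\mathbb P[(s,x)\text{ is bad}]\le\kappa s^{-A}\qquad\text{for all }x\text{ and all }s\le u.\tag{$H_u$}$$
With $C$ as in Lemma 2.3(b), we always take $\beta$ so large that
$$2e^{Cs}e^{-\beta s/4}\le e^{-\beta s/8}\le\kappa s^{-A}\qquad\text{for all }s\ge1.\tag{4.2}$$

We now split $\log Z$ into local terms. Order the sites lexicographically. The *anchor* of a contour is the first site through which it passes. Let $\mathcal A^+$ be obtained from $\mathcal A(s,V)$ by adding the contours in $V$ of mass $s$ with anchor $\le z$. Define $\mathcal A^-$ in the same way with anchor $<z$. Put
$$g^V_{s,z}(\tau)=\log\frac{Z(\tau,\mathcal A^+)}{Z(\tau,\mathcal A^-)}\ge0,\qquad\text{so that}\qquad\log Z(\tau,\mathcal A(u,V))=\sum_{s<u}\sum_{z\in V}g^V_{s,z}(\tau).\tag{4.3}$$
The same construction works for the image of the order under $j\mapsto-j$. All estimates below hold for each order, and from now on $g$ denotes the average of the two versions. With $L_u=uR_u$, define
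$$G^u_z=\beta^{-1}\sum_{s<u}g_{s,z}^{B(z,4L_u)},\qquad\phi^u=G^{2u}-G^u\quad(u=1,2,4,\dots).$$
Note that $G^1=0$.

**Proposition 4.1.** *There is $K=K(D)\ge\max\{\ell_0,12\}$ with the following property. Let $A\ge\max\{3D+7,8a+1\}$, and let $\kappa$ be small enough in terms of $A$ and $D$. If $(H_{2u})$ holds, then $\phi^u$ is a potential of range $\ell=Ku^4$ that satisfies (3.1).*

The proof uses three lemmas. Declare each pair $(s,x)$ *open* with probability $e^{-\beta s/8}$, independently of the other pairs and of the disorder. A pair is *marked* if it is open or bad, and we then call $B^*(s,x)$ a marked ball of mass $s$.

**Lemma 4.2.** *If $\mathcal A$ is regular in $V$, a contour $\Gamma$ is present under $\mu_{\tau,\mathcal A}$ with probability at most $\sup_{\tau_0}w_V(\Gamma|\tau_0)$.*

*Let $\sigma_1,\sigma_2$ be independent samples from two such measures, with cubes $V_1,V_2$. They can be coupled with the open pairs so that $(s,x)$ is marked whenever $\sigma_i$ has a contour of mass $s$ with anchor $x$ and $B(x,R_s)\subset V_i$.*

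*Proof.* Let $|\Gamma|=s$. Condition on all other contours of mass at least $s$. Let $\tau_0$ be the configuration obtained by erasing the smaller contours, and then $\Gamma$ if it is present. By Lemma 2.3(a), the smaller contours range over $\Omega(\tau_0,\mathcal A(s,V))$ when $\Gamma$ is absent. When $\Gamma$ is present they range over $\Omega(\tau_0',\mathcal A(s,V))$, where $(\tau_0,\tau_0')$ is the $\Gamma$-pair. The conditional odds of $\Gamma$ are therefore $w_V(\Gamma|\tau_0)$.

Revealing the contours in decreasing order of mass, we dominate them by independent variables. Group these by mass and anchor, and use (4.2). ∎

Next let $\tau_1,\tau_2$ be backgrounds. Let the *seed* $S$ be a finite set containing all sites where they differ, together with the neighbours of those sites. Let $\sigma_i$ be a decoration of $\tau_i$.

A contour of $\sigma_1$ or $\sigma_2$ is *inner* if its halo is joined to $S$ by a chain of intersecting halos of such contours. Otherwise it is *outer*. Let $Q$ be the union of $S$ and the inner halos. Exchanging $\sigma_1$ and $\sigma_2$ on $Q$ gives a pair $(\tilde\sigma_1,\tilde\sigma_2)$.

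**Lemma 4.3.** *The configuration $\tilde\sigma_1$ is a decoration of $\tau_2$. Its contours are the inner ones of $\sigma_2$ and the outer ones of $\sigma_1$. The symmetric statement holds for $\tilde\sigma_2$. The exchange is an involution and preserves the sum of the energies.*

*Consequently, if it maps an event $\mathcal E$ into $\Omega(\tau_2,\mathcal A_1')\times\Omega(\tau_1,\mathcal A_2')$, then*
$$Z(\tau_1,\mathcal A_1)\,Z(\tau_2,\mathcal A_2)\;(\mu_{\tau_1,\mathcal A_1}\otimes\mu_{\tau_2,\mathcal A_2})[\mathcal E]\le Z(\tau_2,\mathcal A_1')\,Z(\tau_1,\mathcal A_2').\tag{4.4}$$

*Proof.* Outer halos are disjoint from $Q$. By (2.3), a site where $\sigma_i\ne\tau_i$ lies in one halo together with all its neighbours. Hence $\sigma_1,\sigma_2,\tau_1,\tau_2$ all agree at both ends of every edge leaving $Q$. This gives the statement on energies and identifies the new defect sets.

An outer contour $\Gamma$ is farther than $20|\Gamma|$ from every inner contour and from every edge in $S$. So the required separations hold, and Lemma 2.3(a) identifies the new contours. The collection of halos is unchanged, hence so is $Q$. ∎

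Let $\pi_u(z)$ be the probability, given the disorder, that a chain of intersecting marked balls of mass at most $u$ joins $B(z,L_u)$ to the complement of $B(z,2L_u)$. It depends only on the disorder in $B(z,4L_u)$.

**Lemma 4.4.** *Let $A\ge3D+7$ and let $\kappa$ be small. Under $(H_u)$,*
$$\mathbb E\,\pi_u(z)\le C\kappa e^{-cu^{1/5}}.\tag{4.5}$$
*If $(H_u)$ holds for all $u$, a chain of marked balls of arbitrary masses joins $B(z,L)$ to the complement of $B(z,2L)$ with probability at most $C\kappa L^{-2}$, for all $L\ge1$.*

*Proof.* Let $p(L)$ be the supremum over $z$ of the probability of such a crossing by balls with $s\le u$ and $R_s\le L$. This event is determined inside $B(z,4L)$, and $p(L)=0$ for $L<800$.

The probability that a marked ball with $s\le u$ and $R_s>L$ meets $B(z,40L)$ is at most
$$q(L)=C\kappa\sum_{s\le u,\ R_s>L}s^{3D-A}\le C\kappa L^{-2}.$$
If no such ball exists, a crossing at scale $20L$ contains two crossings at scale $L$. Their centres can be chosen among $C$ points on the spheres of radii about $25L$ and $35L$, so the two crossings are independent. Thus
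$$p(20L)\le Cp(L)^2+q(L).$$
For small $\kappa$, induction gives $p(L)\le C\kappa L^{-2}$. Together with the bound on $q$, this proves the last assertion.

For $L\ge R_u$ we have $q(L)=0$, so $Cp$ is at least squared at each step. There are at least $\log_{20}u-1$ steps between $R_u$ and $L_u$, which gives (4.5). ∎

*Proof of Proposition 4.1.* By (2.3), $\phi^u_z$ depends only on $B(z,5L_{2u})$, which lies in $B(z,\ell)$ for large $K$. It is invariant under vertical translations.

Consider the reflection $j\mapsto-j$, combined with a change of sign of the spins and of the fields. It preserves $H$, the defects and the law of the disorder. It exchanges the two orders, and it exchanges $\zeta^{+\infty}$ with $\zeta^{-\infty}$. Hence $\phi^u$ is a potential.

We claim that if $s\le u$ and the cubes $V_1,V_2$ contain $B(z,4L_u)$, then
$$|g^{V_1}_{s,z}(\tau)-g^{V_2}_{s,z}(\tau)|\le-\log(1-\pi_u(z)).\tag{4.6}$$
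Take $\sigma_1$ from the family $\mathcal A^+$ of $V_1$ and $\sigma_2$ from the family $\mathcal A^-$ of $V_2$, both with background $\tau$. Use the seed $B(z,L_u)$. By Lemma 4.2, $Q\subset B(z,2L_u)$ with probability at least $1-\pi_u(z)$. A contour of mass $s$ with anchor $z$ is always inner. So on this event the exchanged pair belongs to the families $\mathcal A^-$ of $V_1$ and $\mathcal A^+$ of $V_2$. Now (4.4), and the same argument with $V_1$ and $V_2$ interchanged, give (4.6).

Next, $e^{-g^V_{s,z}}$ is, for each order, the probability under $\mu_{\tau,\mathcal A^+}$ that no contour of mass $s$ has anchor $z$. If $(s,z)$ is not bad and $V\supset B(z,R_s)$, Lemma 4.2 and (4.2) give $g^V_{s,z}\le2\kappa s^{-A}$.

Put $\varrho=\sqrt\kappa\,u^{1-A}$. Suppose that $\pi_u(z)\le\varrho/u$ and that no pair $(s,z)$ with $u\le s<2u$ is bad. Then the two bounds above give $\|\phi^u_z\|\le4\varrho$. By $(H_{2u})$ and (4.5), this supposition fails with probability at most $C_A\varrho$, where $C_A$ depends only on $A$ and $D$.

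In all cases, counting configurations and bounding their energies gives
$$\|\phi^u_z\|\le Cu\sum_{x\in B(z,\ell)}\Big(1+|h_x|+\sum_{e\ni x}|J_e-1|\Big).$$
For large $K$, Jensen's inequality then yields $\mathbb E\exp(2\|\phi^u_z\|/\ell^{D+1})\le C$. By the Cauchy–Schwarz inequality,
$$\mathbb E\exp\big(\|\phi^u_z\|/\ell^{D+1}\big)\le1+C_A\kappa^{1/4}u^{(1-A)/2}.$$
The right side is at most $1+(Ku^4)^{-a}$ when $A\ge8a+1$ and $\kappa$ is small. ∎

## 5 The Peierls bound

**Proposition 5.1.** *There is $A=A(D)$ such that, for every small enough $\kappa>0$, there are $\epsilon_0>0$ and $\beta_0$ for which $(H_m)$ holds for all $m$ whenever $\epsilon\le\epsilon_0$ and $\beta\ge\beta_0$.*

*Proof.* Assume $(H_{m-1})$ and fix a site $x_0$. Put $W=B(x_0,R_m)$ and $W'=B(x_0,R_m/2)$. A threshold $m_0$ will be chosen at the end.

- If $m\le m_0$, set $r=u=1$.
- If $m>m_0$, set $r=m^{1/(10D)}$ and let $u$ be the largest power of $2$ with $(Ku^4)^a\le r$. Then $u\ge m^{c_1}$, where $c_1=1/(50Da)$.

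Call the disorder *good* if the following three conditions hold. They involve only the disorder in $W$.

**(G1)** No pair $(s,z)$ with $u\le s<r$ and $z\in W'$ is bad.

**(G2)** If $m>m_0$, then $\pi_u(z)\le m^{-10D}$ for all $z\in W'$.

**(G3)** For every contour $\Gamma$ through $W'$ of mass $s\in[r,m]$, and every $\Gamma$-pair,
$$H(\tau')-H(\tau)-\Delta G^u\ge\tfrac34s .$$

Suppose the disorder is good. Fix any cube $V\supset W$ and any values of the disorder outside $W$. In Steps I and II we prove, by induction on $s\in[r,m]$, that
$$w_V(\Gamma|\tau)\le e^{-\beta s/2}\tag{5.1}$$
for every background $\tau$ and every contour $\Gamma$ of mass $s$ through a site $x\in B(x_0,140m^2(m-s))$.

**Step I. Removing the intermediate masses.** Put $S=B(x,60m^2)$, $U=B(x,80m^2)$ and $V'=B(x,120m^2)$. Let $(\tau,\tau')$ be the $\Gamma$-pair. Take independent samples from $\mu_{\tau',\mathcal A(s,V)}$ and $\mu_{\tau,\mathcal A(u,V')}$, with seed $S$.

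A contour of mass $s'<s$ whose halo meets $U$ passes through $B(x,140m^2)$. If $s'\ge u$, its weight is at most $e^{-\beta s'/4}$, by (G1) or by the induction on $s$. By Lemma 4.2, some contour of this kind is present with probability at most
$$Cm^{2D}\sum_{s'\ge u}e^{-\beta s'/8}\le\tfrac14 .$$
The last inequality holds for $m>m_0$ because $u\ge m^{c_1}$, and for $m\le m_0$ when $\beta$ is large.

A chain of halos of mass less than $u$ that joins $S$ to the complement of $U$ produces the crossing defining $\pi_u(z)$, for some $z$ at distance $70m^2$ from $x$. By Lemma 4.2 and (G2), such a chain has probability at most
$$Cm^{2D}\cdot m^{-10D}=Cm^{-8D}.\tag{5.2}$$
For $m\le m_0$ there are no such halos.

So with probability at least $1/2$, we have $Q\subset U$ and all inner contours have mass less than $u$. On this event each of the two exchanged samples has its contours in the same family as before. By (4.4),
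$$w_V(\Gamma|\tau)\le2e^{-\beta[H(\tau')-H(\tau)]}\,\frac{Z(\tau',\mathcal A(u,V'))}{Z(\tau,\mathcal A(u,V'))}.\tag{5.3}$$

**Step II. Expanding the ratio.** If $u=1$, the ratio in (5.3) equals $1$. Otherwise expand its logarithm by (4.3).

For $z\in B(x,100m^2)$, (4.6) and (G2) allow us to replace $g^{V'}_{s',z}$ by $g_{s',z}^{B(z,4L_u)}$, with error at most $2m^{-10D}$.

For the other $z\in V'$ we have $G^u_z(\tau')=G^u_z(\tau)$. We claim that also
$$|g^{V'}_{s',z}(\tau')-g^{V'}_{s',z}(\tau)|\le Cm^{-8D}.$$
Sample from $\mu_{\tau',\mathcal A^+}$ and $\mu_{\tau,\mathcal A^-}$, with seed $S$. The bound (5.2) applies to these samples too. When $Q\subset U$, every contour with anchor $z$ is outer. Hence (4.4) gives
$$Z(\tau',\mathcal A^+)Z(\tau,\mathcal A^-)(1-Cm^{-8D})\le Z(\tau,\mathcal A^+)Z(\tau',\mathcal A^-).$$
Interchanging $\tau$ and $\tau'$ proves the claim.

There are at most $Cum^{2D}$ terms, so the errors add up to at most $1$. The ratio in (5.3) is therefore at most $e^{1+\beta\Delta G^u}$. By (G3),
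$$w_V(\Gamma|\tau)\le2e\cdot e^{-3\beta s/4}\le e^{-\beta s/2}$$
for large $\beta$. This proves (5.1).

**Step III. Probability of (G2) and (G3).** Let $m\le m_0$. Conditions (G1) and (G2) are empty. By (2.4), (G3) holds if $|h|$ and $|J-1|$ are small enough throughout $W$. For small $\epsilon$ this has probability at least $1-\kappa m_0^{-A}$. Then (5.1) with $s=m$ proves $(H_m)$.

Let now $m>m_0$. We have $H=H_0+\sum_z\phi^0_z$, where
$$\phi^0_z(\tau)=-h_z\tau_z+\tfrac12\sum_{e=\{z,z'\}}(J_e-1)\,\mathbf 1\{\tau_z\ne\tau_{z'}\}.$$
For small $\epsilon$, this is a potential of range $K$ satisfying (3.1). Also $G^u$ is the sum of the $\phi^{u'}$ over the powers of two $u'<u$, and Proposition 4.1 applies to each of them.

All these potentials have ranges $\ell$ with $\ell^a\le r$, and the sum of $1/\ell$ over them is at most $3/K\le1/4$. So (2.4) and Proposition 3.1 give (G3), outside an event of probability $e^{-m^c}$. By (4.5) the same is true of (G2). By (2.1) it is also true of

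**(G4)** $|h|\le r$ and $|J-1|\le r$ throughout $W$.

**Step IV. Repairing (G1).** Condition (G1) fails too often for the induction to close. We show that it can be restored by a small change of the disorder.

Let $F_1,\dots,F_M$ be the events excluded in (G1). Then $M\le m^{3D+1}$, and $\mathbb P[F_i]\le m^{-c_1A}$ by $(H_{m-1})$. We take $A$ so large that $Mm^{-c_1A}\le1/m$. Each $F_i$ depends only on the disorder in a cube of radius at most $R_r$ contained in $W$.

As long as some $F_i$ occurs, choose the first one and resample the disorder in its cube. Let $n=\lceil A\rceil+1$.

Fix a sequence $i_1,\dots,i_n$, and let $\omega_j$ be the disorder after resampling the cubes of $F_{i_1},\dots,F_{i_j}$. Each $\omega_j$ has law $\mathbb P$. The events $\{\omega_{j-1}\in F_{i_j}\}$ are independent, since the variables read by one of them are replaced before the next is examined. Summing over the sequences gives two bounds.

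- The procedure makes $n$ resamplings with probability at most $(Mm^{-c_1A})^n\le m^{-A-1}$.
- One of the first $n+1$ disorders visited violates (G2), (G3) or (G4) with probability at most $3(n+1)M^ne^{-m^c}\le m^{-A-1}$.

Outside these two events, the procedure ends at a good disorder $\omega'$. It differs from $\omega$ only in $W$, and the sum of the absolute differences is at most $CnrR_r^D\le Cn\sqrt m$. By (4.1), the logarithm of any nonzero weight changes by at most $C\beta n\sqrt m\le\beta m/4$.

Applying (5.1) to $\omega'$ with $s=m$, we conclude that $(m,x_0)$ is not bad for $\omega$. Therefore
$$\mathbb P[(m,x_0)\text{ is bad}]\le2m^{-A-1}\le\kappa m^{-A}.$$

**Choice of the parameters.** The constants $a$, $K$ and $c_1$ depend only on $D$. We take $A=\max\{3D+7,\ 8a+1,\ (3D+2)/c_1\}$, and then $\kappa$ as in Proposition 4.1. Next we choose $m_0$ so that all inequalities used for $m>m_0$ hold. These are uniform in large $\beta$ and small $\epsilon$. Finally we choose $\epsilon_0$ and $\beta_0$. ∎

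## 6 The infinite volume limit

*Proof of Theorem 2.1.* Fix $k$ and a small $\kappa$, and apply Proposition 5.1. For $m=2^n$, let $\nu^\Lambda_m$ be the measure $\mu_{\zeta^k,\mathcal A(m,V_m)}$ with $V_m=B(0,3R_m)$.

**Step I. Convergence.** Let $m,m'>D(4L+1)^D$. Take independent samples from $\nu^\Lambda_m$ and $\nu^\Lambda_{m'}$, with seed $B(0,L)$, and let $\mathcal E=\{Q\subset B(0,2L)\}$.

On $\mathcal E$ the inner contours have mass less than $\min\{m,m'\}$. So the exchange is a measure preserving involution of $\mathcal E$, and it swaps the two configurations on $B(0,L)$. The total variation distance between the two marginals on $B(0,L)$ is thus at most the probability of $\mathcal E^c$. By Lemmas 4.2 and 4.4, its expectation is at most $C\kappa L^{-2}$.

Take $m'=2m$ and $L$ of order $m^{1/D}$, and sum over $m$. This shows that $\nu_m^\Lambda$ converges almost surely to a measure $\nu^\Lambda$. The same comparison shows that translating the cubes $V_m$ by a fixed vector does not change the limit. Hence $\nu^{\mathbb Z^D}$ is covariant under horizontal translations.

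The comparison also applies to $\nu_m^{\Lambda_N}$ and $\nu_m^{\mathbb Z^D}$, with $L=N/2$. Here we mark the pairs that are bad for either domain, which only doubles $\kappa$. The resulting bound $C\kappa N^{-2}$ is summable. So $\nu^{\Lambda_N}\to\nu^{\mathbb Z^D}$ almost surely.

**Step II. The Gibbs property.** Fix $x\in\Lambda$, and take $L$ of order $m^{1/D}$ as above. Let $\sigma$ have law $\nu^\Lambda_m$, and form $Q$ from its halos alone, with seed $B(0,L)$. Let $\sigma^x$ be obtained by flipping the spin at $x$.

Suppose $Q\subset B(0,2L)$, with $m$ large. The defects of $\sigma^x$ in $Q$, taken as a single part, form a separated partition together with the outer contours of $\sigma$. By Lemma 2.3(a), all contours of $\sigma^x$ belong to $\mathcal A(m,V_m)$.

Therefore, almost surely, the $\nu^\Lambda_m$-probability that $\sigma^x$ also lies in $\Omega(\zeta^k,\mathcal A(m,V_m))$ tends to $1$. On that event the conditional law of $\sigma_x$ is the Gibbs kernel. The limit $\nu^\Lambda$ satisfies the DLR equation at every site of $\Lambda$, so it is a Gibbs measure in $\Lambda$.

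If $\Lambda=\Lambda_N$, no defect joins two sites outside $\Lambda$, so $\sigma=\zeta^k$ there. By uniqueness, $\nu^{\Lambda_N}=\mu^k_N$. We set $\mu^k=\nu^{\mathbb Z^D}$.

**Step III. Rigidity.** By (2.3), a path on which $\sigma\ne\zeta^k$ is covered by a chain of intersecting halos. The probability that $x$ lies in a marked ball is at most $C\kappa$. Together with Lemmas 4.2 and 4.4, this gives
$$\limsup_{m\to\infty}\mathbb E\,\nu_m^\Lambda[\mathcal D^k(x,L)]\le C\kappa(1+L)^{-2}.$$
The event is local, so the bound passes to the limit. Taking $C\kappa\le\delta$ proves (i) and (ii).

**Step IV. Distinct states.** By the ergodic theorem, the average of $\mu^k(\sigma_x)$ over the layer of height $j$ exists almost surely and equals $\mathbb E\,\mu^k(\sigma_{(0,j)})$. Since $\delta<1/2$, it has the sign of $\zeta^k_{(0,j)}$. These sign sequences are distinct. For $k=\pm\infty$ the averages do not depend on $j$, by vertical invariance, and the same holds for any mixture of these two measures. This proves (iii). ∎

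*Proof of Corollary 2.2.* Take a weak limit point, as $\beta\to\infty$, of the joint law $\mathbb P(d\omega)\mu^k(d\sigma)$. It is invariant under horizontal translations, has marginal $\mathbb P$, and satisfies (2.2).

The event that flipping a given finite set lowers the energy by more than $\eta>0$ is open. Its probability at inverse temperature $\beta$ is at most $e^{-\beta\eta}$, so it is null in the limit. The conditional law of $\sigma$ given $\omega$ is the required measure. ∎

## 7 Appendix: Geometry of the contours

We prove Lemma 2.3.

**(a)** Start from single edges. As long as two clusters violate the separation condition, merge them. Two sets that lie in different parts of a separated partition satisfy the condition. So, by induction, each cluster lies in one part of any separated partition of any set containing it.

The final clusters therefore form a separated partition that refines all others, and each of them is a contour. Its restriction to a part of another separated partition is separated. If that part is a contour, the restriction is trivial. This gives uniqueness.

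**(b)** Apply the merging procedure to a contour of mass $m$. At each merger, link two closest edges of the two clusters. We obtain a spanning tree whose links have length at most $10m$. This gives the bound on the halo.

At most $m/u$ links are longer than $20u$. Indeed, such a link merges two clusters of mass greater than $u$, and so lowers the number of such clusters by one. That number increases only when a cluster of mass greater than $u$ is formed from two of mass at most $u$. The clusters so formed are disjoint, so this happens at most $m/u$ times. Applying this bound to $u,2u,4u,\dots$, the link lengths $\lambda$ satisfy
$$\sum_{\lambda>20u}\log(2+\lambda)\le C\frac mu\log2u .$$

Walk around the tree from an edge containing $x$, using each link twice. Retain the starting edge, every $u$-th edge after it, and every edge reached through a link longer than $20u$. At most $5m/u$ edges are retained, and every edge of the contour is within $20u^2$ of one of them. The displacements $z_i$ between consecutive retained edges satisfy
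$$\sum_i\log(2+|z_i|)\le C\frac mu\log2u .$$
Since $\sum_z(2+|z|)^{-D-1}$ converges on $(\frac12\mathbb Z)^D$, there are at most $\exp(C\frac mu\log2u)$ such sequences. For $u=1$ every edge is retained, which gives the bound $e^{Cm}$.

**(c)** For each edge of $\Gamma$, take the cube of radius $2$ around one of its endpoints. As long as two boxes intersect, replace them by the smallest box containing both. The sum of the diameters does not increase. We end with disjoint boxes, of total diameter at most $4|\Gamma|$, that contain the edges of $\Gamma$ in their interiors.

No defect touches the boundary of any of these boxes. Each horizontal section of such a boundary is connected, so $\sigma$ is constant on it. These constants are nondecreasing in the height. Thus $\sigma$ agrees with a flat configuration on the boundary of each box. Extending that configuration to the whole box removes exactly the defects in $\Gamma$.

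Finally, two configurations with the same horizontal defects are equal or opposite on each layer. If they differ at finitely many sites, they are equal. ∎
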